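\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm,hyperref}
\usepackage[letterpaper, portrait, margin=25.5mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Ko}{\mathcal{K}}
\newcommand{\Ml}{M_{\mathrm{loc}}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Local multiplier algebras and innerness of derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every derivation of the local multiplier algebra of a separable C*-algebra is inner. This answers a question raised by Pedersen in 1978. The proof adapts a local test from the theory of order convergence to the ideals of a C*-algebra, and combines it with a Baire category argument and the noncommutative Grothendieck inequality. We also show that separability cannot be omitted. Namely, we construct a prime C*-algebra of density $\aleph_{1}$ with a derivation which is not implemented by any local multiplier. The local multiplier algebra of this C*-algebra has an outer derivation.\\

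\emph{Keywords:} C*-algebras, Local multipliers, Derivations;

MSC2020 46L05, 46L57, 47B47.
\end{abstract}

\section{Introduction}

This article is concerned with the derivations of the local multiplier algebra $\Ml(A)$ of a C*-algebra $A$. Sakai \cite{sakai} proved that a derivation of a simple C*-algebra is implemented by a multiplier. For general algebras this fails, and Elliott \cite{elliott} and Pedersen \cite{ped} introduced $\Ml(A)$ in order to have more implementing elements. Every derivation of $A$ extends to $\Ml(A)$, and it was shown in \cite{ped} that for a separable $A$ the extension is inner. Two questions go back to that work (see also \cite{am} and \cite{am3}). If $A$ is separable, is \emph{every} derivation of $\Ml(A)$ inner? Is separability needed in Pedersen's theorem? We answer both in the affirmative.

Let us recall what was known. The first question has a positive answer if $A$ is simple, and also if $\Ml(A)$ is simple or an AW*-algebra (see \cite{sakai} and \cite{olesen}). The last case includes the algebras whose irreducible representations are all finite dimensional (see \cite{gogic}). Somerset \cite{som} gave a positive answer for the unital separable algebras whose primitive spectrum contains a dense $G_{\delta}$ set of closed points, and Ara and Mathieu \cite{am3} relaxed ``unital'' to ``quasicentral''. In all these cases $\Ml(\Ml(A))=\Ml(A)$. This equality fails in general \cite{am2}, and even for $A=\Co[0,1]\otimes\Ko(\ell_{2})$ (see \cite{afm}). To the best of our knowledge both questions have remained open.\medskip

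Our approach comes from vector lattices. If $A=\Co(X)$, for a compact $X$, then the ideals of $A$ correspond to the open sets, and the self-adjoint part of $\Ml(A)$ is the order completion of that of $A$. We borrow two principles from Bilokopytov's study \cite{bil} of order convergence. The first one (\cite[Theorems 6.2 and 7.1]{bil}) is that unbounded order convergence is detected by finding, within every nonzero piece of the space, a smaller nonzero piece on which a uniform estimate holds. The second one (\cite[Propositions 2.4 and 8.1]{bil}) is that good behavior of a net or an operator spreads from individual elements to the closed ideal that they generate. The statements in \cite{bil} do not apply to noncommutative algebras, and so we prove the counterparts that we need.

In Section \ref{tests} we reduce innerness of derivations to a test of the first kind (Proposition \ref{test}). The benefit is that essential ideals are replaced with nonzero ones. In a separable algebra the latter have a countable base, while the former usually do not. Section \ref{props} contains a quantitative version of the second principle (Proposition \ref{prop}). In Section \ref{baires} the countable base allows us to apply Baire's theorem, and to show (Proposition \ref{baire}) that a single ideal serves for approximating the values of a derivation on a whole strict neighborhood of $0$ in the self-adjoint unit ball of a multiplier algebra.\medskip

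These tools are put together in Section \ref{mains}, where we prove (Theorem \ref{main}) that $\Ml(A)$ has only inner derivations, for every separable $A$. In Section \ref{exs} we construct (Theorem \ref{ex}) a prime C*-algebra of density $\aleph_{1}$ for which both this result and Pedersen's theorem fail.

Several other ingredients have predecessors. Exhaustion by orthogonal ideals and the use of the edge of the spectrum are classical in the theory of derivations (see \cite{ped} and \cite[Section 8.6]{pedb}), and Corollary \ref{edge} should be regarded as essentially known. The polar decomposition trick in Lemma \ref{row} is adapted from Haagerup \cite{haa0}, and the lemma was suggested by Dickson's result \cite{dickson} that close C*-algebras have close spaces of rows. The space in Lemma \ref{cork} is a finite piece of a Tychonoff-type corkscrew. For the role of the topology of the spectrum in implementing derivations by multipliers see \cite{aept}.\bigskip

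\textbf{Local multipliers. }Everywhere below an \emph{ideal} is closed and two-sided, and a \emph{contraction} is an element of norm at most $1$. The annihilator of an ideal $J$ of $A$ is denoted by $J^{\bot}$, and its multiplier algebra by $M(J)$. An ideal $L$ is \emph{essential} if $L^{\bot}=\{0\}$, or equivalently, if it has a nonzero intersection with every nonzero ideal. If $L'\subset L$ are essential, restriction embeds $M(L)$ into $M(L')$. The C*-direct limit of this system is $B=\Ml(A)$; we refer to \cite{am} for its basic theory. Thus, $A\subset B$, and the union of $M(L)$ over the essential ideals $L$ is dense in $B$. A nonzero ideal of $B$ has a nonzero intersection with some $M(L)$, hence with $L$, and so with $A$.

For any ideal $J$ the ideal $J\oplus J^{\bot}$ is essential, and so $M(J)\subset M(J)\oplus M(J^{\bot})\subset B$. Let $z_{J}$ be the unit of $M(J)$. If $L$ is essential, then both $M(L)$ and $z_{J}$ are contained in $M(J\cap L)\oplus M(J^{\bot}\cap L)$, where $z_{J}=(1,0)$. It follows that $z_{J}$ is a central projection of $B$, that $z_{J\cap L}=z_{J}$ and $z_{J}B=\Ml(J)$, and that
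\begin{equation}\label{norm}
\|z_{J}b\|=\sup\left\{\|a'ba\|:~ a,a'\in J \mbox{ are contractions}\right\},\quad b\in B.
\end{equation}
If $J\subset I$ are ideals and $m\in M(I)$, then $z_{J}m\in M(J)$ is the restriction of $m$ to $J$.\medskip

\textbf{Derivations. }A \emph{derivation} of a C*-algebra is a linear self-map $\delta$ with $\delta(ab)=(\delta a)b+a\delta b$. It is \emph{inner} if $\delta=\ad m=[m,\cdot]$, for an element $m$ of the algebra. Every derivation is bounded, vanishes on central projections, leaves ideals invariant, and is implemented by a bounded operator in each irreducible representation (see \cite[Section 8.6]{pedb}). We call $\delta$ \emph{hermitian} if $\delta(a^{*})=-(\delta a)^{*}$, for every $a$. Any derivation is of the form $\delta_{1}+i\delta_{2}$ with hermitian $\delta_{1},\delta_{2}$. If an element implements a hermitian derivation, then so does its real part.

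\section{A local test for innerness}\label{tests}

In this section $A$ is an arbitrary C*-algebra and $B=\Ml(A)$. The following test is modeled on \cite[Theorem 7.1]{bil}, with nonzero ideals in place of nonempty open sets.

\begin{proposition}\label{test}
Assume that for every hermitian derivation $\delta$ of $B$ with $\|\delta\|\le 1$ and every nonzero ideal $I$ of $A$ there are a nonzero ideal $J\subset I$ and a self-adjoint $m\in M(J)$ such that
\begin{equation}\label{good}
\|m\|\le 2\quad\mbox{and}\quad \left\|z_{J}\left(\delta b-[m,b]\right)\right\|\le\tfrac{1}{2}\|b\|,\mbox{ for every } b\in B.
\end{equation}
Then every derivation of $B$ is inner.
\end{proposition}
\begin{proof}
Let $\delta$ be hermitian with $\|\delta\|\le 1$. Take a maximal family $\left(J_{i}\right)$ of mutually orthogonal nonzero ideals, each of which admits a self-adjoint $m_{i}\in M(J_{i})$ satisfying \eqref{good}. By maximality and our assumption, $L=\bigoplus J_{i}$ is essential. Let $m=(m_{i})\in\prod M(J_{i})=M(L)$. Applying \eqref{norm} to $L$ we get $\|b\|=\sup_{i}\|z_{J_{i}}b\|$, for every $b\in B$. Hence, $\|m\|\le 2$ and $\|\delta-\ad m\|\le\frac{1}{2}$.

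The derivation $\delta-\ad m$ is again hermitian. Rescaling and repeating the argument produces self-adjoint $b_{0},b_{1},...\in B$ with $\|b_{n}\|\le 2^{1-n}$ and $\|\delta-\ad(b_{0}+...+b_{n})\|\le 2^{-n-1}$. Thus, $\delta=\ad\sum b_{n}$. Since hermitian derivations span all derivations, the claim follows.
\end{proof}

\section{Propagation of an estimate to an ideal}\label{props}

In this section $C\subset A$ are C*-subalgebras of the algebra $\Lo(H)$ of bounded operators on a Hilbert space, and $x\in\Lo(H)$ and $\eps\ge 0$ are such that
\begin{equation}\label{near}
\dist\left([x,c],A\right)\le\eps\|c\|,\quad c\in C.
\end{equation}
We will use two inequalities for finite sums. The first one is the estimate for the product of a row, a diagonal matrix and a column:
\begin{equation}\label{rdc}
\Big\|\sum a_{i}r_{i}b_{i}^{*}\Big\|\le\Big\|\sum a_{i}a_{i}^{*}\Big\|^{1/2}\max_{i}\|r_{i}\|\,\Big\|\sum b_{i}b_{i}^{*}\Big\|^{1/2}.
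\end{equation}
The second one is the noncommutative Grothendieck inequality of Pisier and Haagerup (see \cite{haa}). It says that for a bounded bilinear form $V$ on $C\times C$ there are states $\varphi_{1},\varphi_{2},\psi_{1},\psi_{2}$ such that $|V(a,b)|^{2}\le\|V\|^{2}\left(\varphi_{1}(a^{*}a)+\varphi_{2}(aa^{*})\right)\left(\psi_{1}(b^{*}b)+\psi_{2}(bb^{*})\right)$. Hence, for self-adjoint $a_{i},b_{i}\in C$ we have
\begin{equation}\label{gt}
\Big|\sum V(a_{i},b_{i})\Big|\le 2\|V\|\Big\|\sum a_{i}^{2}\Big\|^{1/2}\Big\|\sum b_{i}^{2}\Big\|^{1/2}.
\end{equation}
The point of the next lemma is that the bound does not depend on the number of summands.

\begin{lemma}\label{row}
If $c_{1},...,c_{n}\in C$ and $\sum c_{i}c_{i}^{*}\le 1$, then $\dist\left(\sum[x,c_{i}]c_{i}^{*},A\right)\le 3\eps$.
\end{lemma}
\begin{proof}
Let $c_{i}=p_{i}w_{i}$ be the polar decomposition with $p_{i}=(c_{i}c_{i}^{*})^{1/2}$, and fix $s\in(0,1)$. The contraction $v_{i}=p_{i}^{s}w_{i}$ belongs to $C$, because $t^{s}$ is a uniform limit on $[0,1]$ of polynomials without a constant term. As $c_{i}=p_{i}^{1-s}v_{i}$ and $v_{i}c_{i}^{*}=p_{i}^{1+s}$, we get
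$$\sum[x,c_{i}]c_{i}^{*}=\sum[x,p_{i}^{1-s}]p_{i}^{1+s}+\sum p_{i}^{1-s}[x,v_{i}]c_{i}^{*}.$$
Put $\lambda_{s}=\|\sum p_{i}^{2-2s}\|^{1/2}$. By \eqref{near} and \eqref{rdc}, the distance from the last sum to $A$ is at most $\eps\lambda_{s}$.

Let $\varphi$ be a functional on $\Lo(H)$ of norm at most $1$ which vanishes on $A$. By \eqref{near}, the form $V(a,b)=\varphi([x,a]b)$ on $C\times C$ has norm at most $\eps$. Since $\sum p_{i}^{2+2s}\le 1$, it follows from \eqref{gt} that $\left|\varphi\left(\sum[x,p_{i}^{1-s}]p_{i}^{1+s}\right)\right|\le 2\eps\lambda_{s}$. By the Hahn--Banach theorem this sum is within $2\eps\lambda_{s}$ of $A$. It remains to note that $\lim_{s\to 0}\lambda_{s}\le 1$.
\end{proof}

\begin{proposition}\label{prop}
Assume that there is $l\in C$ with $\|l\|=1$ and $\dist(lx,A)<\eta$. Then there is a nonzero ideal $N$ of $C$ such that $\dist(xc,A)\le(3\eps+2\eta)\|c\|$, for every $c\in N$.
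\end{proposition}
\begin{proof}
Write $lx=a+r$, where $a\in A$ and $\|r\|<\eta$. Let $d=\left(l^{*}l-\frac{1}{4}\right)^{+}\ne 0$ and $w=\psi(l^{*}l)l^{*}\in C$, where $\psi(t)=1/\max\{t,\frac{1}{4}\}$. Then $\|w\|\le 2$ and $dwl=d$. If $c_{1},...,c_{n}\in Cd$ and $u=\sum c_{i}c_{i}^{*}\le 1$, then $c_{i}x=c_{i}wlx$, and so
$$xu=\sum[x,c_{i}]c_{i}^{*}+\sum c_{i}wac_{i}^{*}+\sum c_{i}wrc_{i}^{*}.$$
The middle sum is in $A$. Hence, Lemma \ref{row} and \eqref{rdc} yield $\dist(xu,A)\le 3\eps+2\eta$.

Let $N$ be the closed span of $CdC$. It is enough to consider $c=\sum_{i=1}^{n}b_{i}b_{i}'$, where $b_{i}\in Cd$ and $b_{i}'\in C$. Put $t=\sum b_{i}b_{i}^{*}$. For $k\in\N$ the element $u_{k}=t\left(t+\frac{1}{k}\right)^{-1}$ has the form considered above, with $c_{i}=\left(t+\frac{1}{k}\right)^{-1/2}b_{i}$. Since $\|(1-u_{k})b_{i}\|^{2}\le\|(1-u_{k})t(1-u_{k})\|\to 0$, we have $u_{k}c\to c$. Therefore, $\dist(xc,A)=\lim\dist(xu_{k}c,A)\le(3\eps+2\eta)\|c\|$.
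\end{proof}

\begin{corollary}[cf. \cite{ped}]\label{edge}
Let $\delta$ be a hermitian derivation of a nonzero C*-algebra $B$ with $\|\delta\|\le 1$, and let $\eta>0$. There are a faithful nondegenerate representation $B\subset\Lo(H)$, an operator $0\le x\le 1$ which implements $\delta$, and a nonzero ideal $N$ of $B$ such that $\dist(xb,B)\le\eta\|b\|$, for every $b\in N$.
\end{corollary}
\begin{proof}
Take the direct sum of a separating family of irreducible representations $\pi:B\to\Lo(H_{\pi})$. In each of them $\delta$ is implemented by a self-adjoint $x_{\pi}$, and we may assume that the minimum of the spectrum of $x_{\pi}$ is $0$. Then $\pi(e^{t\delta}b)=e^{tx_{\pi}}\pi(b)e^{-tx_{\pi}}$, for $t>0$. The maps $y\mapsto[x_{\pi},y]$ and $y\mapsto e^{tx_{\pi}}ye^{-tx_{\pi}}$ on $\Lo(H_{\pi})$ have norms $\|x_{\pi}\|$ and $e^{t\|x_{\pi}\|}$. By Kaplansky's density theorem these norms do not exceed $\|\delta\|$ and $\|e^{t\delta}\|$, respectively. Hence, $x=\bigoplus x_{\pi}$ satisfies $0\le x\le 1$ and $\|e^{t\delta}\|\ge e^{t\|x\|}$.

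Choose a contraction $b\in B$ with $\|e^{t\delta}b\|\ge\frac{1}{2}e^{t\|x\|}$, and let $l\in B$ be the normalization of $e^{t\delta}b=e^{tx}be^{-tx}$. Then $\|lx\|\le 2\|e^{-tx}x\|<\frac{1}{t}$. Now take $t=\frac{2}{\eta}$ and apply Proposition \ref{prop} with $C=A=B$ and $\eps=0$.
\end{proof}

\section{A Baire category argument}\label{baires}

Throughout this section $A$ is separable and $\delta$ is a derivation of $B=\Ml(A)$. If $I$ is an ideal of $A$, we endow $M(I)$ with the \emph{strict topology}, generated by the seminorms $m\mapsto\|ma\|+\|am\|$, where $a\in I$. Let $h\in I$ be a strictly positive contraction. On every closed ball of $M(I)$ the strict topology is induced by the complete separable metric $\|(m-n)h\|+\|h(m-n)\|$. Multiplication is jointly continuous on bounded sets, and the unitary group of $M(I)$ is a Polish group.

We need the following facts about Polish spaces (see \cite[Theorems 9.9, 18.1, 21.6 and 21.10]{kechris}). Analytic sets have the Baire property and are universally measurable. If $F$ is a non-meager subset of a Polish group with the Baire property, then $FF^{-1}$ is a neighborhood of the unit (Pettis). If all sections $R_{\omega}$ of a closed set $R\subset\Omega\times Y$ are nonempty, then there is a universally measurable map $\omega\mapsto y_{\omega}\in R_{\omega}$ (Jankov and von Neumann).

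\begin{lemma}\label{lsc}
If $J\subset I$ are ideals of $A$, then $(c,m)\mapsto\|z_{J}\delta c-m\|$ is lower semicontinuous on $M(I)\times M(J)$.
\end{lemma}
\begin{proof}
For $a,a'\in J$ the element $a'(\delta c)a=\delta(a'ca)-(\delta a')ca-a'c\,\delta a$ depends norm-continuously on $c$, and $a'ma$ depends norm-continuously on $m$. Now use \eqref{norm}.
\end{proof}

Each value of $\delta$ is close to a multiplier of some ideal. We now make the choice of the ideal uniform.

\begin{proposition}\label{baire}
Let $I$ be a nonzero ideal of $A$, let $h\in I$ be a strictly positive contraction, and let $\eps>0$. There are a nonzero ideal $J\subset I$ and $\rho\in(0,1)$ such that for every self-adjoint contraction $c\in M(I)$ with $\|ch\|\le\rho$ there is $m\in M(J)$ with $\|z_{J}\delta c-m\|\le\eps$. The same is then true for every ideal contained in $J$.
\end{proposition}
\begin{proof}
Let $\left\{a_{n}\right\}_{n\in\N}$ be dense in the set of positive elements of $I$ of norm $1$, and let $J_{n}\ne\{0\}$ be the ideal generated by $\left(a_{n}-\frac{1}{2}\right)^{+}$. Every nonzero ideal $J\subset I$ contains some $J_{n}$. Indeed, it is enough to take $a_{n}$ with $\dist(a_{n},J)<\frac{1}{2}$.

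Let $G$ be the unitary group of $M(I)$, and let
$$F_{n}=\left\{u\in G:~ \|z_{J_{n}}\delta u-m\|\le\tfrac{\eps}{2},\mbox{ for some } m\in M(J_{n})\right\}.$$
Any such $m$ has norm at most $\|\delta\|+\eps$. So, by Lemma \ref{lsc}, $F_{n}$ is a projection of a closed subset of a Polish space, and thus is analytic. If $u\in G$, there are an essential ideal $L$ and $m\in M(L)$ with $\|\delta u-m\|\le\frac{\eps}{2}$, and then $u\in F_{n}$ whenever $J_{n}\subset I\cap L$. Hence, $G=\bigcup F_{n}$, and so some $F=F_{n}$ is non-meager. Put $J=J_{n}$.

By the theorem of Pettis there is $\rho\in(0,1)$ such that $FF^{-1}$ contains every $u\in G$ with $\|(u-z_{I})h\|+\|h(u-z_{I})\|<3\rho$. Since $\delta z_{I}=0$, for $v,w\in G$ we have $\delta(vw^{*})=(\delta v)w^{*}-vw^{*}(\delta w)w^{*}$. As $z_{J}G\subset M(J)$, it follows that for every $u\in FF^{-1}$ there is $m\in M(J)$ with $\|z_{J}\delta u-m\|\le\eps$.

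Let $c$ be as in the statement, and let $u=(z_{I}-c^{2})^{1/2}+ic\in G$. Then $u-z_{I}$ is normal and $|u-z_{I}|^{2}\le 2c^{2}$. Hence, $\|(u-z_{I})h\|$ and $\|h(u-z_{I})\|$ are at most $\sqrt{2}\rho$, and so $u,u^{*}\in FF^{-1}$. Since $c=\frac{1}{2i}(u-u^{*})$, the required $m$ exists. For an ideal $J'\subset J$ replace $m$ with $z_{J'}m$.
\end{proof}

We will also need to average the approximating multipliers.

\begin{lemma}\label{aver}
Let $J\subset I$ be ideals of $A$, let $\Omega$ be a compact metric space with a Borel probability measure, and let $\omega\mapsto c_{\omega}$ be a strictly continuous map from $\Omega$ into the unit ball of $M(I)$. Assume that for every $\omega$ there is $m_{\omega}\in M(J)$ with $\|z_{J}\delta c_{\omega}-m_{\omega}\|\le\eps$. Then there is $m\in M(J)$ such that for all contractions $a,a'\in J$ we have
$$\Big\|\int_{\Omega}a'(\delta c_{\omega})c_{\omega}a\,d\omega-a'ma\Big\|\le\eps.$$
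\end{lemma}
\begin{proof}
The integrand is norm-continuous by the formula in the proof of Lemma \ref{lsc}. According to that lemma, the admissible pairs $(\omega,m_{\omega})$ form a closed subset of the product of $\Omega$ and a ball in $M(J)$. Hence, we may choose $m_{\omega}$ in a universally measurable way. For $a\in J$ the maps $\omega\mapsto m_{\omega}c_{\omega}a$ and $\omega\mapsto am_{\omega}c_{\omega}$ are then bounded and measurable, with values in the separable space $J$. The Bochner integrals $ma=\int m_{\omega}c_{\omega}a\,d\omega$ and $am=\int am_{\omega}c_{\omega}\,d\omega$ form a double centralizer of $J$, and so define $m\in M(J)$. Finally, $\|a'(\delta c_{\omega}-m_{\omega})c_{\omega}a\|\le\eps$, for every $\omega$.
\end{proof}

\section{Derivations in the separable case}\label{mains}

In the next two lemmas $A\ne\{0\}$ is separable, $\delta$ is a hermitian derivation of $B=\Ml(A)$ with $\|\delta\|\le 1$, and $\eps=\frac{1}{112}$. We apply Corollary \ref{edge} and intersect the resulting ideal with $A$. This gives a representation $B\subset\Lo(H)$, an operator $0\le x\le 1$ with $\delta=[x,\cdot]$, and a nonzero ideal $I_{0}$ of $A$ such that
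\begin{equation}\label{zero}
\dist(xa,B)\le\eps\|a\|,\quad a\in I_{0}.
\end{equation}
We first show that on a smaller ideal $B$ can be replaced with $A$ in this estimate.

\begin{lemma}\label{one}
There is a nonzero ideal $I_{1}$ of $A$ such that $\dist(xa,A)\le 22\eps\|a\|$, for every $a\in I_{1}$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{baire} to $I_{0}$ and a strictly positive contraction $h\in I_{0}$, and get $J$ and $\rho$. Using functional calculus define $e=\min\{h/\rho,1\}\in I_{0}$ and $g=1-e$; note that $gh=\rho ge$. By \eqref{zero}, $xe$ is within $2\eps$ of a multiplier of some essential ideal. Replacing $J$ with its intersection with that ideal we may assume that
\begin{equation}\label{head}
\dist(xea,A)\le 2\eps\|a\|,\quad a\in J.
\end{equation}
Let $C=\overline{gJg}$, which is a hereditary C*-subalgebra of $A$ contained in $J$. If $C=\{0\}$, then $gaa^{*}g=0$, and so $a=ea$, for every $a\in J$. In this case we can take $I_{1}=J$. Assume that $C\ne\{0\}$, and let us verify the conditions of Proposition \ref{prop}.\medskip

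If $c\in C$, then $ch=\rho ce$, and so Proposition \ref{baire} applies to every self-adjoint contraction in $C$. Any such contraction $c$ is a product of two self-adjoint contractions $c_{1},c_{2}\in C\subset J$. Hence, $\delta c=(z_{J}\delta c_{1})c_{2}+c_{1}(z_{J}\delta c_{2})$ is within $2\eps$ of $J$. Splitting into the real and imaginary parts we get $\dist([x,c],A)\le 4\eps\|c\|$, for every $c\in C$.

Next, take a positive $c\in C$ of norm $1$. By \eqref{zero} and passing to the adjoints, there are an essential ideal $L$ and $m\in M(L)$ with $\|cx-m\|<2\eps$. Choose a contraction $a\in L$ with $\|ac\|^{2}>\frac{1}{2}$. Then $l_{0}=ca^{*}ac\in C$ satisfies $\|l_{0}\|>\frac{1}{2}$ and $\|l_{0}x-ca^{*}am\|<2\eps$. As $ca^{*}am\in A$, for $l=l_{0}/\|l_{0}\|$ we have $\dist(lx,A)<4\eps$.\medskip

Proposition \ref{prop} now gives a nonzero ideal $N$ of $C$ with $\dist(xc,A)\le 20\eps\|c\|$, for $c\in N$. Let $I_{1}\subset J$ be the ideal of $A$ generated by $N$. Since $C$ is hereditary, $I_{1}\cap C=N$. If $a\in I_{1}$, then $gaa^{*}g\in I_{1}\cap C=N$, and so $u_{k}ga\to ga$, where $(u_{k})$ is a contractive approximate unit of $N$. Hence, $\dist(xga,A)=\lim\dist(xu_{k}ga,A)\le 20\eps\|a\|$. Adding \eqref{head} completes the proof.
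\end{proof}

A second application of Proposition \ref{baire} lets us assemble these approximations into a single multiplier.

\begin{lemma}\label{two}
There are a nonzero ideal $J$ of $A$ and a self-adjoint $m\in M(J)$ such that $\|a'(x-m)a\|\le 28\eps$, for all contractions $a,a'\in J$.
\end{lemma}
\begin{proof}
Apply Proposition \ref{baire} to $I_{1}$ and a strictly positive contraction $h\in I_{1}$, and get $J$ and $\rho$. Choose continuous $\varphi_{j}\ge 0$ on $[0,1]$, for $j\ge 0$, such that $\sum\varphi_{j}^{2}=1$ on $(0,1]$, the function $\varphi_{0}$ is supported in $[\rho/2,1]$, and $\varphi_{j}$ is supported in $[2^{-j-1}\rho,2^{-j+1}\rho]$, for $j\ge 1$. At each point at most two of these functions are nonzero. Put $f_{j}=\varphi_{j}(h)\in I_{1}$.

It is enough to prove the estimate for $a=\psi(h)a_{0}$ and $a'=a_{0}'\psi(h)$, where $a_{0},a_{0}'\in J$ are contractions and $0\le\psi\le 1$ is continuous and vanishes near $0$. For such elements $f_{j}a=0=a'f_{j}$ when $j$ is large. Since $xf_{j}^{2}=f_{j}xf_{j}+(\delta f_{j})f_{j}$, we have
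\begin{equation}\label{three}
a'xa=a'(\delta f_{0})f_{0}a+\sum_{j\ge 0}a'f_{j}xf_{j}a+\sum_{j\ge 1}a'(\delta f_{j})f_{j}a,
\end{equation}
where the sums are finite. We will approximate the three terms by means of multipliers which do not depend on $a,a'$.\medskip

There are an essential ideal $L$ and $m_{0}\in M(L)$ with $\|(\delta f_{0})f_{0}-m_{0}\|\le\eps$. Replacing $J$ with $J\cap L$ we may assume that $J\subset L$.\medskip

For every $j$ take a contraction $e_{j}\in I_{1}$ with $e_{j}f_{j}=f_{j}$. By Lemma \ref{one}, $xe_{j}=b_{j}+r_{j}$, where $b_{j}\in A$ and $\|r_{j}\|\le 23\eps$; in particular, $\|b_{j}\|\le 2$. The partial sums of $\sum f_{j}b_{j}f_{j}$ are bounded due to \eqref{rdc}, and they stabilize after multiplication from either side by any $\psi(h)$ as above. Hence, the series converges strictly to some $m_{1}\in M(I_{1})$. By \eqref{rdc} again, the second term in \eqref{three} is within $23\eps$ of $a'm_{1}a$.\medskip

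Let $\Omega=\{-1,1\}^{\N}$ with the uniform product measure, and let $c_{\omega}=\frac{1}{2}\sum_{j\ge 1}\omega_{j}f_{j}$. This is a self-adjoint contraction in $M(I_{1})$, which depends strictly continuously on $\omega$ and satisfies $\|c_{\omega}h\|\le\rho$. We have
$$4a'(\delta c_{\omega})c_{\omega}a=4a'xc_{\omega}^{2}a-4a'c_{\omega}xc_{\omega}a=\sum_{j,k\ge 1}\omega_{j}\omega_{k}a'(\delta f_{j})f_{k}a,$$
with finitely many nonzero summands. The integral of this expression over $\Omega$ is the third term in \eqref{three}. By the choice of $J$ and $\rho$, Lemma \ref{aver} applies, and so there is $m_{2}\in M(J)$ such that this term is within $4\eps$ of $a'm_{2}a$.\medskip

Thus, $m=z_{J}(m_{0}+m_{1})+m_{2}\in M(J)$ satisfies the estimate. Since $x$ is self-adjoint, so does $m^{*}$, and hence so does the real part of $m$.
\end{proof}

We can now answer Pedersen's question.

\begin{theorem}\label{main}
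If $A$ is a separable C*-algebra, then every derivation of $\Ml(A)$ is inner. The same holds if every nonzero ideal of $A$ contains a nonzero separable ideal.
\end{theorem}
\begin{proof}
We verify the condition of Proposition \ref{test}. Let $\delta$ be a hermitian derivation of $B=\Ml(A)$ with $\|\delta\|\le 1$, and let $I$ be a nonzero ideal, which we may assume separable. Then $\delta$ restricts to $z_{I}B=\Ml(I)$, and for $J\subset I$ the condition \eqref{good} only involves this restriction. Hence, we may assume that $A=I$.

Let $J$ and $m$ be given by Lemma \ref{two}. By \eqref{norm}, $\|m\|\le\|x\|+28\eps\le 2$. Let $L$ be an essential ideal, let $b\in M(L)$, and let $a,a'\in J\cap L$ be contractions. Then $ba,a'b\in J$, and so
$$\left\|a'(\delta b-[m,b])a\right\|=\left\|a'(x-m)(ba)-(a'b)(x-m)a\right\|\le 56\eps\|b\|=\tfrac{1}{2}\|b\|.$$
Since $\delta b-[m,b]\in B$ and $z_{J\cap L}=z_{J}$, it follows from \eqref{norm} that $\|z_{J}(\delta b-[m,b])\|\le\frac{1}{2}\|b\|$. The elements $b$ of this kind are dense in $B$, and so \eqref{good} holds.
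\end{proof}

\begin{corollary}
If $A$ is separable, then every $*$-automorphism $\alpha$ of $\Ml(A)$ with $\|\alpha-\mathrm{id}\|<2$ is inner.
\end{corollary}
\begin{proof}
By a theorem of Kadison and Ringrose \cite{kr}, $\alpha$ lies on a norm-continuous one-parameter group of $*$-automorphisms. Hence, $\alpha=e^{i\delta}$, for a hermitian derivation $\delta$. We have $\delta=\ad m$, for a self-adjoint $m\in\Ml(A)$, and so $\alpha$ is the conjugation by $e^{im}$.
\end{proof}

\begin{example}
For $A=\Co[0,1]\otimes\Ko(\ell_{2})$ the algebra $\Ml(A)$ has only inner derivations, even though it differs from its own local multiplier algebra by \cite{afm}.
\qed\end{example}

\section{A non-separable counterexample}\label{exs}

In this section we show that the results above fail at the first uncountable density. The obstruction is a function on a non-normal space which has small jumps, but is far from every continuous function.

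Fix $n\in\N$. For $t=(t_{0},...,t_{n})\in[0,\omega_{1}]^{n+1}$ let $\sigma(t)=\{i:~ t_{i}<\omega_{1}\}$. Let $T_{n}$ consist of all $t$ for which $\sigma(t)$ is either a singleton or a pair of consecutive integers. This is the union of $n$ compact squares with their common corner $(\omega_{1},...,\omega_{1})$ removed. Hence, $T_{n}$ is locally compact and not compact, and it is covered by the open sets $U_{i}=\{t\in T_{n}:~ i\in\sigma(t)\}$. Define $\tau:T_{n}\to[0,1]$ by $\tau(t)=\frac{1}{n}\max\sigma(t)$.

\begin{lemma}\label{cork}
If $f:T_{n}\to\R$ is continuous, then $\sup|f-\tau|\ge\frac{1}{2}$.
\end{lemma}
\begin{proof}
A continuous real function on $[0,\omega_{1})$ is eventually constant (see \cite[5.12]{gj}). Let $p_{i}$ be the eventual value of $f$ on the edge $\{t:~\sigma(t)=\{i\}\}$. Write $f(\alpha,\beta)$ for the restriction of $f$ to the square with the coordinates $t_{i}=\alpha$ and $t_{i+1}=\beta$, and let $q$ be the eventual value of $f(\alpha,\alpha)$. For a large countable $\alpha$ we have $f(\alpha,\omega_{1})=p_{i}$, and so $f(\alpha,\beta)=p_{i}$, for all sufficiently large $\beta$. Hence, there are arbitrarily large countable ordinals $\alpha_{1}<\alpha_{2}<...$ with $f(\alpha_{k},\alpha_{k+1})=p_{i}$. Passing to the limit yields $p_{i}=q$, and by symmetry $p_{i+1}=q$. Thus, $p_{0}=p_{n}$, while $\tau$ equals $0$ on the first edge and $1$ on the last one.
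\end{proof}

\begin{theorem}\label{ex}
There are a prime C*-algebra $A$ of density $\aleph_{1}$ and a derivation $\delta$ of $A$ which is not implemented by any element of $\Ml(A)$. In particular, the extension of $\delta$ to $\Ml(A)$ is an outer derivation.
\end{theorem}
\begin{proof}
We will construct Hilbert spaces $H_{k}$, C*-algebras $\Ko(H_{k})\subset A_{k}\subset\Lo(H_{k})$, and non-invertible positive $x_{k}\in\Lo(H_{k})$ such that $\|x_{k}\|\ge 1$ and $[x_{k},A_{k}]\subset A_{k}$. Start with $H_{1}=\C^{2}$, $A_{1}=\Lo(H_{1})$ and a projection $x_{1}$ of rank $1$.

Given the $k$-th triple, let $n=2^{k}$ and $T=T_{n}$. Let $W=\C\xi\oplus E_{0}\oplus...\oplus E_{n}$, where $\xi$ is a unit vector and each $E_{i}$ is a copy of $H_{k}$. For $t\in T$ put $W_{t}=\C\xi\oplus\bigoplus_{i\in\sigma(t)}E_{i}$, and view $\Ko(W_{t})$ as a corner of $\Ko(W)$. Define
$$S=\left\{s\in\Co_{0}\left(T,\Ko(W)\right):~ s(t)\in\Ko(W_{t}),\mbox{ for every } t\in T\right\}.$$
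Since the sets $U_{i}$ are open, the values of the elements of $S$ at $t$ fill up $\Ko(W_{t})$. Each $W_{t}$ reduces the operators $\pi(a)=0\oplus a\oplus...\oplus a$, where $a\in A_{k}$, as well as $y=0\oplus\bigoplus_{i}\left(x_{k}-\frac{i}{n}\right)$. Hence, these operators multiply $S$ into itself from both sides. Let $D$ be the C*-algebra of the operators $\bigoplus_{t\in T}\left(\pi(a)+s(t)\right)|_{W_{t}}$, where $a\in A_{k}$ and $s\in S$. Here $a$ and $s$ are uniquely determined, because $\|\pi(a)|_{W_{t}}\|=\|a\|$, for every $t$, while $s$ vanishes at infinity.

Let $y_{t}=y|_{W_{t}}+\tau(t)$. This operator is the direct sum of the scalar $\tau(t)$ on $\C\xi$, a copy of $x_{k}$, and possibly a copy of $x_{k}+\frac{1}{n}$. Hence, it is positive and non-invertible, and $\|x_{k}\|\le\|y_{t}\|\le\|x_{k}\|+2^{-k}$. Define
$$H_{k+1}=\Big(\bigoplus_{t\in T}W_{t}\Big)\otimes\ell_{2},\qquad A_{k+1}=D\otimes 1+\Ko(H_{k+1}),\qquad x_{k+1}=\Big(\bigoplus_{t\in T}y_{t}\Big)\otimes 1.$$
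We identify $A_{k}$ and $S$ with their images in $A_{k+1}$. As $D\otimes 1$ contains no nonzero compact operators, $A_{k+1}$ is the direct sum of $A_{k}$ and the ideal $S+\Ko(H_{k+1})$. The commutator with $x_{k+1}$ agrees with $[x_{k},\cdot]$ on $A_{k}$ and with $[y,\cdot]$ on $S$, and so it preserves $A_{k+1}$. This completes the step.\medskip

Let $A$ be the direct limit of the algebras $A_{k}$. It has density $\aleph_{1}$, since every $T_{n}$ has cardinality and weight $\aleph_{1}$. The commutators with $x_{k}$ define a hermitian derivation $\delta$ of $A$ with $\|\delta\|\le r$, where $r=\lim\|x_{k}\|\le 2$. A nonzero ideal of $A$ has a nonzero intersection with $A_{k}$, and so contains $\Ko(H_{k})$, for all large $k$. In particular, $A$ is prime.

The retractions $A_{j+1}\to A_{j}$ given by the direct sums above are $*$-homomorphisms which commute with $\delta$. For every $k$ they induce a retraction $A\to A_{k+1}$. Composing it with the quotient map onto $D$ and the evaluation at $t\in T$ we get representations $\theta_{t}:A\to\Lo(W_{t})$ such that
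$$\Ko(W_{t})\subset\theta_{t}(A),\qquad\theta_{t}(\delta a)=[y_{t},\theta_{t}(a)],\qquad t\mapsto\langle\theta_{t}(a)\xi,\xi\rangle\mbox{ is continuous},$$
for every $a\in A$.\medskip

Assume that $\delta$ is implemented by an element of $\Ml(A)$, which can be chosen self-adjoint, and let $\eta=\frac{1}{20}$. Then there are a nonzero ideal $L$ and a self-adjoint $m\in M(L)$ with
\begin{equation}\label{close}
\|\delta a-[m,a]\|\le 2\eta\|a\|,\quad a\in L.
\end{equation}
Since $L$ is prime, $pLq\ne\{0\}$, for any nonzero $p,q\in M(L)$. Taking for $p$ and $q$ functions of $m$ supported near the two ends of its spectrum, we see that the diameter of the spectrum is at most $\|\ad m|_{L}\|\le r+2\eta$. Adding a scalar we may assume that $0\le m\le r+2\eta$.

Fix $k$ such that $\Ko(H_{k})\subset L$ and $\|x_{k}\|\ge r-\eta$, and consider the objects from the $k$-th step. Let $e$ be the projection onto $\C\xi$. Given $t^{0}\in U_{i}$, take a real continuous $\varphi$ with a compact support in $U_{i}$ which equals $1$ near $t^{0}$. Let $p\in\Ko(H_{k})$ be a projection of rank $1$, and let $v\in\Ko(W)$ be a partial isometry from the copy of $pH_{k}$ in $E_{i}$ onto $\C\xi$. Then $\varphi v\in S$ and $\varphi^{2}e=(\varphi v)\pi(p)(\varphi v)^{*}\in L$.

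It follows that for every $t$ the ideal $\theta_{t}(L)$ of $\theta_{t}(A)$ contains $e$, and so contains $\Ko(W_{t})$. Hence, $\theta_{t}|_{L}$ extends to a unital representation of $M(L)$; let $m_{t}$ be the image of $m$. The function $f(t)=\langle m_{t}\xi,\xi\rangle$ is continuous, because near $t^{0}$ it coincides with $\langle\theta_{t}(m\cdot\varphi^{2}e)\xi,\xi\rangle$.

By \eqref{close}, the commutator with the self-adjoint operator $m_{t}-y_{t}$ has norm at most $2\eta$ on $\Ko(W_{t})$. This norm is the diameter of the spectrum of $m_{t}-y_{t}$, and so $\|m_{t}-y_{t}-\lambda_{t}\|\le\eta$, for some $\lambda_{t}\in\R$. Since $m_{t}\ge 0$ and $y_{t}$ is positive and non-invertible, we have $\lambda_{t}\ge-\eta$. Since $m_{t}\le r+2\eta$ and $\|y_{t}\|\ge r-\eta$, we have $\lambda_{t}\le 4\eta$. Therefore,
$$|f(t)-\tau(t)|=|\langle(m_{t}-y_{t})\xi,\xi\rangle|\le 5\eta=\tfrac{1}{4},$$
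for every $t\in T$. This contradicts Lemma \ref{cork}.
\end{proof}

The proof of Theorem \ref{main} relies on the separability of the ideals, and so it cannot be iterated. This leaves the following.

\begin{question}
If $A$ is separable, is every derivation of $\Ml(\Ml(A))$ inner?
\end{question}

\end{document}
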